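# Critical-Point Codes: Lossy Compression and Channel Simulation with Cube-Root Redundancy in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $n$ copies of a channel can be simulated exactly, in expected polynomial time, with communication within $O(n^{1/3+\epsilon})$ of the mutual information, for every $\epsilon>0$. This holds for the additive Gaussian noise channel and for every discrete memoryless channel whose transition matrix has linearly independent rows. The latter class contains all binary-input channels and $q$-ary symmetric channels of positive capacity. As a result, we obtain polynomial-time lossy source codes with the same redundancy, including covering codes for Hamming distortion. To our knowledge, the best earlier guarantee for polynomial-time lossy codes is the redundancy $n^{1/2+\epsilon}$ of polar codes with large kernels. Our codewords are approximate critical points of a logarithmically correlated Gaussian field. The encoder finds one by local ascent and describes it by bits-back coding.

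## I. Introduction

In channel simulation [2], [5], an encoder sends a message from which a decoder produces a noisy version of the encoder's input. For $n$ independent uses of a channel, the expected message length is at least $nI(X;Y)$, and we call the excess the *redundancy*. Sampling schemes attain redundancy $O(\log n)$ [3], [4], but take exponential time.

Zhao and Li [1] combined linear codes with rejection sampling to get both low redundancy and low complexity. Their BCH-based scheme has almost optimal cost, but exponential complexity. Their polar-based scheme has polynomial complexity, but is only shown to have redundancy $o(n)$. This leaves the question of how small the redundancy of a polynomial-time scheme can be.

The bounds known from polarization stop at the exponent $1/2$ [15]. In channel coding that exponent is optimal. In channel simulation and lossy compression it is far from the optimum $\log n$.

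In this work, we lower the exponent to $1/3$. We show that:

- A sample of $\mathcal N(\mu,I_d)$ can be sent exactly in polynomial time using $|\mu|^2/2+O((1+|\mu|^2)^{1/3+\epsilon})$ nats, whatever the dimension $d$ is.
- The Gaussian channel, and every discrete memoryless channel (DMC) with linearly independent rows, can be simulated exactly in polynomial time with redundancy $O(n^{1/3+\epsilon})$.
- The same redundancy is achievable in polynomial time for lossy compression of a Gaussian source, and for covering $\mathbb F_q^n$ by Hamming balls.

All three results rest on one component, the *critical-point quantizer*. Its loss is governed by the spacing of eigenvalues at the edge of a random matrix, which is where the exponent $1/3$ comes from.

The results are asymptotic, and the polynomials have large degree, so we make no practical claim. We leave open the case of linearly dependent rows, and whether polynomial time allows an exponent below $1/3$.

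## II. Related Works

### A. Channel Simulation

Without a complexity constraint, the optimal redundancy is logarithmic and well understood [6], [7]. PolarSim [8] simulates symmetric binary-output channels in $O(n\log n)$ time with redundancy $o(n)$. It was extended to nonstationary channels in [9], and used for channels with discrete input and continuous output in [10].

A redundancy $O(n^{1/3}\log^{2/3}n)$ for binary-input symmetric channels appears in [11]. That bound rests on the near-optimal scheme of [1], for which no polynomial-time implementation is known. Its exponent comes from quantizing crossover probabilities and is unrelated to ours.

Our last step, which accepts a proposal only if it has a prescribed type, follows [1].

### B. Structured Codes for Lossy Source Coding

The optimal redundancy of lossy coding is of order $\log n$ [12]. Polar codes achieve the rate-distortion function [13], with a polynomially small gap [14]. With large kernels they achieve redundancy $n^{1/2+\epsilon}$ [15, Corollary 6.18]; see [16] for channel coding. For Gaussian sources, sparse regression codes with polynomial-time encoding have a gap of order $\log\log n/\log n$ per symbol [17].

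### C. Spin Glasses and Bits-Back Coding

Spin glasses were first used as codes by Sourlas [18]. The marginal nature of logarithmic correlations was observed by Fyodorov and Sommers [20]. Our search is a variant of Subag's Hessian ascent with orthogonal steps [19]. We analyze it by following resolvents along characteristics, as in [22]. Our counting argument is a discrete form of the Kac–Rice computation in [21].

Bits-back coding and the chaining of messages are described in [23], and bits-back coding has been applied to channel simulation before [24]. We also use random features [25] and a discrete form of stochastic localization [26].

### Notations

Logarithms are natural, and lengths are in nats. Write $|\cdot|$ for the Euclidean norm, $\hat v:=v/|v|$, and $\varphi$ for the standard Gaussian density. Constants may depend on the channel, the input law and $\epsilon$. We take $\epsilon<1/10$ and rescale it freely.

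An event holds *with high probability* (w.h.p.) in $k$ if, for every fixed $D$, the constants of the construction can be chosen to make its probability $1-O(k^{-D})$. Size parameters are always assumed sufficiently large.

## III. The Channel Simulation Setting and Main Results

The encoder and the decoder share unlimited randomness, independent of the input $\mathbf x$. The encoder may also use private randomness. It sends a prefix-free message of length $|M|$. The simulation is *exact* if the decoder's output has the prescribed law for every $\mathbf x$.

We count operations on real numbers. Arithmetic, rounding, elementary functions, the Gaussian distribution function, and uniform or Gaussian draws have unit cost. Spectral decomposition and the maximization of a quadratic function on a sphere count as polynomial-time operations.

We use two standard codes. A positive integer $j$ can be sent with $O(\log(j+1))$ nats. A sequence with computable conditional probabilities can be sent with $-\log(\text{probability})+O(1)$ nats.

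**Theorem 1.** *Let $W$ be a DMC with at least two inputs, whose rows $W(\cdot|x)$ are linearly independent. Let $p$ be a positive input distribution, with output distribution $p_Y$. There is an exact simulation scheme for $n$ copies of $W$, with expected running time polynomial in $n$, such that for every $\mathbf x$,*
$$\mathbb E|M|\le\sum_{i=1}^n D_{\rm KL}\big(W(\cdot|x_i)\,\|\,p_Y\big)+O(n^{1/3+\epsilon}).$$
*In particular, the cost is $nI(X;Y)+O(n^{1/3+\epsilon})$ for i.i.d. inputs with law $p$.*

**Theorem 2.**

*(a) For every $\mu\in\mathbb R^d$ known to the encoder, an exact sample of $\mathcal N(\mu,I_d)$ can be sent in expected time polynomial in $d$ and $|\mu|$, with*
$$\mathbb E|M|\le|\mu|^2/2+O\big((1+|\mu|^2)^{1/3+\epsilon}\big).$$

*(b) Let $X$ be nonconstant with $\mathbb Ee^{cX^2}<\infty$ for some $c>0$. Assume $\mathbb Ee^{wX-tX^2/2}$ is computable in polynomial time, as for Gaussian or finite-valued $X$. Let $Y=X+N$ with independent $N\sim\mathcal N(0,1)$. For i.i.d. inputs, $n$ copies of this channel can be simulated exactly in expected polynomial time with*
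$$\mathbb E|M|\le nI(X;Y)+O(n^{1/3+\epsilon}).$$

**Corollary 3.**

*(a) Let $0<\alpha<1-1/q$, and let $R(\alpha)$ be the Hamming rate-distortion function of the uniform source on $\mathbb F_q$. There is a deterministic code of fixed length $nR(\alpha)+O(n^{1/3+\epsilon})$ that reproduces every $\mathbf x\in\mathbb F_q^n$ within distance $\alpha n$. It is specified by polynomially many numbers, and it encodes and decodes in polynomial time.*

*(b) An i.i.d. $\mathcal N(0,1)$ source can be compressed with mean squared error $\alpha\in(0,1)$ in expected polynomial time, using common randomness and expected length $\frac n2\log\frac1\alpha+O(n^{1/3+\epsilon})$.*

## IV. Protocols with Payloads

Our codewords will be points at which a random function behaves atypically. We do not know how to enumerate these points. Instead, we let other data choose the function, send the point in full, and recover the excess cost.

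**Definition 4.** A protocol *carries* $a$ nats if its encoder is also given an arbitrary string of length $a$, the *payload*, which the decoder recovers. Its *net length* is $|M|-a$. Its guarantees must hold for every payload.

Suppose the common randomness contains $K$ independent lists. List $j$ has $Q$ i.i.d. entries, where $Q$ is a power of two. A payload of $K\log Q$ nats selects one entry $\xi_j$ from each list. The law of $(\xi_1,\dots,\xi_K)$ does not depend on the payload.

**Lemma 5.** *Suppose the encoder computes a name $m$ from the selected entries and from variables independent of the lists. For each fixed $m$, let $L_j=L_j(m;\xi_1,\dots,\xi_j)>0$ be computable weights whose mean over $\xi_j$ is $1$. Once $m$ is sent, the payload can be sent, with probability at least $1-\beta$, using*
$$K\log Q-\log\prod_jL_j+\log\prod_j\Big(1+\frac{L_j}Q\Big)+\log\frac1\beta+O(1)$$
*nats. It never uses more than $K\log Q+O(1)$ nats.*

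*Proof.* Code the indices in order, giving each entry of list $j$ a probability proportional to its weight. The selected entry has probability $L_j/(Q\bar L_j)$, where $\bar L_j$ is the average weight in the list.

Given $m$ and the selected entries, the $\bar L_j$ are independent, with means at most $1+L_j/Q$. Apply Markov's inequality to their product. For the last claim, use a flag to switch to the uncoded indices when they are shorter. ∎

Protocols with independent randomness can be *chained*. The first $a_j$ nats of the current message, padded if necessary, become the payload of protocol $j$, and the rest is appended. A header records the lengths and parameters. The decoder unwinds the protocols in reverse order.

**Lemma 6.** *If protocol $j$ carries $a_j$ nats and has net length at most $b_j$, then the chained message has length at most*
$$\sum_jb_j+\max_j\Big(a_j-\sum_{i<j}b_i\Big)$$
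*plus the total length of the headers.*

*Proof.* Apart from headers, the successive lengths satisfy $\ell_j\le\max\{\ell_{j-1},a_j\}+b_j$ with $\ell_0=0$. The bound follows by induction. ∎

## V. Critical-Point Quantizer

A random codebook of $e^{z^2/2}$ unit vectors contains one whose correlation with a given Gaussian vector is about $z$. The following theorem attains this trade-off efficiently.

**Theorem 7.** *For every large $k$, there is a polynomial-time protocol that carries at most $k\log^6k$ nats and, given $\zeta\sim\mathcal N(0,I_{k^2})$, conveys a unit vector $w$. W.h.p., $z:=\langle w,\zeta\rangle$ satisfies $k/8\le z^2/2\le k/2$, and the net length is at most $z^2/2+k^{1/3+\epsilon}$.*

We describe the construction here. The complete proof is in Appendix C. Set
$$\epsilon_0=\epsilon/3,\qquad \eta=k^{-1/3+\epsilon_0},\qquad s_t=(1-\eta)^t,\qquad \Delta=k\eta^2\log^2k.$$
Let $T$ be the first time with $s_T\le k^{-100}$. Write $s=s_T$, $\Lambda=\log(1/s)$ and $r=\sqrt{1-s}$.

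On the unit ball of $\mathbb R^k$, the source defines the field
$$G_\zeta(u):=z_0\langle\zeta,u\otimes u\rangle,\qquad z_0:=\sqrt{k/2}.$$
We add an independent centered Gaussian field $G$ with covariance $k\rho(\langle u,v\rangle)$, where $\rho(q):=\sum_{j\ge3}q^j/j$. The sum $H=G+G_\zeta$ has covariance $k(-\log(1-q)-q)$, where $q=\langle u,v\rangle$.

The *ascent* starts from $u_0=0$ and $\mathcal V_0=\mathbb R^k$. At step $t$, it maximizes the second-order Taylor polynomial of $H$ at $u_t$ over increments $x\in\mathcal V_t$ with $|x|^2=\eta s_t$. It then sets $u_{t+1}=u_t+x$ and $\mathcal V_{t+1}=\mathcal V_t\cap x^\perp$. Hence $|u_t|^2=1-s_t$.

**Lemma 8.** *W.h.p., $H(u_T)\ge k\Lambda-\Delta$.*

The proof is in Appendix A. The field $G$ has infinitely many parameters, so we replace it by a finite one. The next lemma is proved in Appendix B.

**Lemma 9.** *For every large constant $C$, one can sample polynomially many elementary functions with the following properties w.h.p. Let $G$ be their linear combination with independent $\mathcal N(0,1)$ coefficients. On $|u|^2,|v|^2\le1-s/2$, its covariance is within $k^{-C}$ of $k\rho(\langle u,v\rangle)$, together with all derivatives of order at most three in each argument. Moreover, Lemma 8 holds for this $G$.*

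**Algorithm 1: Critical-point quantizer**

*Encode:*

1. Use the payload to select the coefficients of $G$ and of a small perturbing field.
2. Run the ascent on $G+G_\zeta$.
3. Move along the sphere $|u|=r$ to a nearby approximate critical point of the perturbed $G$.
4. Send a rounded version $u$ of this point.
5. Send the payload by Lemma 5. The weights favor fields that are high and have a small gradient at $u$.

*Decode:* Read $u$, recover the payload, and output $w=\hat u\otimes\hat u$.

Step 4 costs $\Theta(k\log k)$ nats, most of which is recovered in Step 5. The net length turns out to be $k\Lambda-G(u)-k/4+O(\Delta)$. By Lemma 8, this is at most $z_0z-z_0^2/2+O(\Delta)\le z^2/2+O(\Delta)$.

## VI. Simulation of Gaussian Channels

We first remove the payload and make the output exactly Gaussian.

**Proposition 10.** *Let $|\mu|^2\le n$. There is a scheme with expected time polynomial in $n$ and $d$ that outputs $\mathbf Y\sim\mathcal N(\mu,I_d)$ exactly. It satisfies $\mathbb E|M|^2=O(n^2)$ and, w.h.p.,*
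$$|M|\le\langle\mu,\mathbf Y\rangle-|\mu|^2/2+n^{1/3+\epsilon}.$$
*The scheme runs independent trials, each with its own shared standard Gaussian matrix $\Gamma$. The output is $\Gamma w$ for the accepted trial, where the unit vector $w$ is decoded without using $\Gamma$.*

*Proof.* Let $e=\hat\mu$, or any unit vector if $\mu=0$. The encoder draws a value from $\mathcal N(|\mu|,1)$ and keeps only the interval $\mathcal I=[j/n,(j+1)/n)$ containing it. Put $Z=1+\sup_{z\in\mathcal I}z^2/2$, and send $n'=n+\lceil Z\rceil$. W.h.p., $n'\le3n$.

In a trial, the vector $\zeta=\Gamma^\top e$ is standard Gaussian. Apply Theorem 7 to disjoint blocks of $\zeta$ with sizes $k_1^2,k_2^2,\dots$, obtaining vectors $w_j$ and correlations $z_j$. With $E_j=\sum_{i\le j}z_i^2/2$, choose
$$k_{j+1}=\Big\lceil\max\big\{n'^{1/3},\ \min\{E_j/\log^7n',\ Z-E_j\}\big\}\Big\rceil,$$
and stop when $E_j\ge Z$. If some call violates the conclusion of Theorem 7, start a new trial with the same $\mathcal I$.

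Each call either multiplies $E_j$ by at least $1+1/(8\log^7n')$, or multiplies $Z-E_j$ by at most $7/8$. Hence there are $O(\log^8n')$ calls. The final $E_j$ is at most $Z+n'^{1/3}$, and call $j$ carries at most $E_{j-1}+2n'^{1/3}\log^6n'$ nats. By Lemma 6, the chained message has length $Z+O(n'^{1/3+2\epsilon})$.

Also send each $z_j$ rounded to a multiple $\tilde z_j$ of $1/n'$, and set $w'=\bigoplus_j\tilde z_jw_j/|\tilde z|$. Then
$$\langle w',\zeta\rangle^2\ge\sum_jz_j^2-\sum_j(z_j-\tilde z_j)^2\ge2Z-1>\sup_{z\in\mathcal I}z^2.$$

Let $e_0$ be an unused coordinate vector, and put $w=w'\cos\theta+e_0\sin\theta$. For uniform $\theta$, the variable $\langle w,\zeta\rangle$ has an arcsine density on an interval $[-R,R]\supseteq\mathcal I$. This density is at least $1/(\pi R)$. Rejection sampling from shared uniform angles therefore gives an angle for which $z:=\langle w,\zeta\rangle$ has exactly the law $\mathcal N(|\mu|,1)$ conditioned on $\mathcal I$. The expected number of proposals is polynomial in $n'$, and we send the accepted index.

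Thus $\langle\mathbf Y,e\rangle=z\sim\mathcal N(|\mu|,1)$. All choices depend on $\Gamma$ only through $\Gamma^\top e$. So the part of $\mathbf Y$ orthogonal to $e$ is an independent standard Gaussian vector, which proves exactness.

W.h.p., $Z\le z^2/2+O(1)$ and $|z-|\mu||\le\log n$. The length bound follows from
$$z^2/2=\langle\mu,\mathbf Y\rangle-|\mu|^2/2+(z-|\mu|)^2/2.$$
The length is always $O(n')$ plus the cost of two geometric indices, which gives the second moment bound. ∎

*Proof of Theorem 2(a).* Send $n=\lceil|\mu|^2\rceil+n_0$ for a large constant $n_0$, and apply Proposition 10. The mean of $\langle\mu,\mathbf Y\rangle-|\mu|^2/2$ is $|\mu|^2/2$. The exceptional event contributes $O(1)$ by the Cauchy–Schwarz inequality. ∎

Proposition 10 codes against the reference law $\mathcal N(0,I)$. A second use of Lemma 5 replaces this reference by the true output law.

**Proposition 11.** *Let $\nu$ be a law on $\mathbb R^d$ known to both parties, such that*
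$$f_t(y):=\int e^{\langle\mu',y\rangle-t|\mu'|^2/2}\,\nu(d\mu')$$
*is computable in polynomial time. Assume one of the following:*

*(i) $\mu$ and the support of $\nu$ lie in the ball of radius $\sqrt K$;*

*(ii) $\mu\sim\nu$ and $\mathbb Ee^{|\mu|^2/K}\le e$.*

*Then a protocol carrying $O(K\log K)$ nats outputs $\mathbf Y\sim\mathcal N(\mu,I_d)$ exactly, in expected polynomial time. W.h.p. in $K$, its net length is at most*
$$\log\frac{\varphi(\mathbf Y-\mu)}{(\nu*\varphi)(\mathbf Y)}+K^{1/3+\epsilon}.$$

*Proof.* Run Proposition 10 with $n=\max\{K,\lceil|\mu|^2\rceil\}$, which is at most $K\log^2K$ w.h.p. In each trial let $\Gamma=\sum_{j=1}^K\Gamma_j$, where the $\Gamma_j$ have $\mathcal N(0,1/K)$ entries and are selected by the payload from fresh lists. The message of Proposition 10 is the name. For the accepted trial, put $S_j=\sum_{i\le j}\Gamma_iw$ and
$$L_j=\frac{f_{j/K}(S_j)}{f_{(j-1)/K}(S_{j-1})}.$$
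For fixed $w$, these weights have conditional mean $1$. Their product is $(\nu*\varphi)(\mathbf Y)/\varphi(\mathbf Y)$.

The differences $\Gamma_j-\Gamma/K$ are independent of everything used to choose $w$. So $(S_j)$ is a Gaussian bridge ending at $\mathbf Y$. Given $\mu$, its increments are therefore i.i.d. $\mathcal N(\mu/K,I/K)$.

It follows that $\mathbb EL_j=\mathbb Ee^{\langle\mu,\mu'\rangle/K}$, where $\mu'$ is drawn from the posterior of $\nu$ given $S_{j-1}$. This is at most $e$ under (i). Under (ii), $\mu'$ has marginal law $\nu$, and Cauchy–Schwarz gives the same bound.

With $Q\approx K^{D+1}$, Markov's inequality gives $\sum_jL_j/Q\le1$ w.h.p. Lemma 5 completes the proof. ∎

We supply the payloads by letting the blocks grow slowly. Divide the $n$ letters into consecutive blocks. A block preceded by $N$ letters has nominal size
$$K_N=\lceil\max\{n^{1/3},Nn^{-\epsilon}\}\rceil,$$
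and the last block is cut short. There are $O(n^\epsilon\log n)$ blocks.

**Lemma 12.** *Let $(\iota_i)_{i\le n}$ be within total variation distance $n^{-\omega(1)}$ of independent variables with $\mathbb Ee^{-\iota_i/2}\le e^{-c}$, where $c>0$. Suppose each block has a protocol that carries $K_N\log^{O(1)}n$ nats and w.h.p. has net length at most $\sum_{i\in\rm block}\iota_i+n^{1/3+\epsilon}$. Then w.h.p. the chained message has length at most $\sum_i\iota_i+O(n^{1/3+3\epsilon})$.*

*Proof.* By the Chernoff bound, w.h.p. $\sum_{i\le N}\iota_i\ge cN-\log^2n$ for all $N$. The maximum in Lemma 6 is then at most
$$\max_N\big(K_N\log^{O(1)}n-cN+\log^2n\big)\le n^{1/3+\epsilon}.$$
Summing over the blocks gives the claim. ∎

*Proof of Theorem 2(b).* Apply Proposition 11(ii) to each block, with $\nu$ the law of its inputs and $K$ a large constant multiple of $K_N$. The moment condition follows from Jensen's inequality.

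Let $\iota_i$ be the information density of $(X_i,Y_i)$. Then $\mathbb Ee^{-\iota_i/2}<1$, since it is the Bhattacharyya coefficient of two distinct laws. So Lemma 12 applies.

Both $|M|$ and $\sum_i\iota_i$ have second moments bounded by a power of $n$ that does not depend on $D$. Hence the exceptional event contributes $O(1)$ to the mean. ∎

## VII. Simulation of Discrete Channels

We now decompose a DMC into a few adaptive Gaussian observations that reveal essentially nothing beyond its output. The proof is in Appendix D.

**Lemma 13.** *Let $W$ and $p$ be as in Theorem 1, and put $T'=\lceil\log^{14}n\rceil$. There are efficiently computable functions $\mu_t\in[-1,1]$ and $\tilde Y$ with the following property. Let $X\sim p$, let*
$$V_t=\mu_t(X;V_1,\dots,V_{t-1})+N_t,\qquad t\le T',$$
*with independent $N_t\sim\mathcal N(0,1)$, and let $\tilde Y=\tilde Y(V_1,\dots,V_{T'})$. Then:*

*(i) the law of $(X,\tilde Y)$ is within $n^{-\omega(1)}$ of $p(x)W(y|x)$;*

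*(ii) with probability $1-n^{-\omega(1)}$, the posterior $\pi_{T'}$ of $X$ given all observations is within $n^{-\omega(1)}$ of $p_{X|Y}(\cdot|\tilde Y)$.*

*Proof of Theorem 1.* We first describe one trial. In each block, run the $T'$ rounds of Lemma 13 on all letters in parallel. Simulate each round by Proposition 11(i) with $K=K_N$. Here $\nu$ is the product law of the signals under the current posteriors.

The rounds of a block carry disjoint pieces of the block's payload and are decoded in forward order. So the decoder knows $\nu$ when it is needed. The net lengths telescope, and their sum is w.h.p. at most
$$\sum_{i\in\rm block}\log\frac{\pi_{i,T'}(x_i)}{p(x_i)}+T'K_N^{1/3+\epsilon}.$$

Every round is exact, so the letters evolve independently given $\mathbf x$. By Lemma 13, the output $\tilde{\mathbf Y}$ is within $n^{-\omega(1)}$ of $W^n(\cdot|\mathbf x)$ in total variation. Moreover, w.h.p. the $i$-th term above is within $n^{-\omega(1)}$ of
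$$\iota_i:=\log\frac{W(\tilde Y_i|x_i)}{p_Y(\tilde Y_i)}.$$
Linear independence gives $W(\cdot|x)\ne p_Y$, so $\sum_y\sqrt{W(y|x)p_Y(y)}<1$ for every $x$. By Lemma 12, after rescaling $\epsilon$, the message of the trial w.h.p. has length at most
$$\sum_i\iota_i+n^{1/3+\epsilon}.\tag{1}$$

We now make the scheme exact. The encoder draws $\mathbf Y'\sim W^n(\cdot|\mathbf x)$ and computes the joint type $\tau$ of $(\mathbf x,\mathbf Y')$. Let $D_0=|\mathcal X||\mathcal Y|+2$. If $\tau$ has probability below $n^{-D_0}$, the encoder sends $\mathbf Y'$ uncoded. This happens with probability $O(n^{-2})$.

Otherwise it runs independent trials. In each, a shared uniform permutation is applied to the input and undone on the output. It accepts the first trial that has joint type $\tau$ and satisfies (1), and sends the index and message of that trial.

For $D>D_0$, the acceptance probability is at least $n^{-D_0}/2$. So the expected time is polynomial, and the index costs $O(\log n)$ on average.

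The law of the accepted output is invariant under all permutations that fix $\mathbf x$. Hence it is uniform on the conditional type class, and the simulation is exact. Finally, $\sum_i\iota_i$ depends only on $\tau$, and its mean over $\tau$ is $\sum_iD_{\rm KL}(W(\cdot|x_i)\|p_Y)$. ∎

*Proof of Corollary 3.* For (a), let $W$ be the $q$-ary symmetric channel with error probability $\alpha$, and let $p$ be uniform. An output at distance $\lfloor\alpha n\rfloor$ from $\mathbf x$ has $\sum_i\iota_i=nR(\alpha)+O(1)$, and this distance occurs with probability $\Omega(n^{-1/2})$.

Accept a trial if it has this distance, satisfies (1), and stays within a large polynomial time limit. For each $\mathbf x$, this has probability at least $1/n$. Now fix all the randomness of $n^3$ trials. With probability at least $1-q^ne^{-n^2}$, every $\mathbf x$ is accepted in one of them. Pad the messages to a common length.

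For (b), apply Theorem 2(b) to $Y=\sqrt{1/\alpha-1}\,X+N$, and output $\mathbb E[X|Y]$. ∎

## Appendix

### A. Proof of Lemma 8

A *GOE matrix* on a subspace of $\mathbb R^k$ means a symmetric Gaussian matrix with off-diagonal variance $1/k$ and diagonal variance $2/k$.

We use eigenvalue rigidity [27, Theorem 2.2]. Let $\gamma_j$ be the upper $j/k$-quantile of the semicircle law on $[-2,2]$. W.h.p., the decreasingly ordered eigenvalues of a $k\times k$ GOE matrix satisfy
$$|\lambda_j-\gamma_j|\le k^{\epsilon_0-2/3}\min\{j,k+1-j\}^{-1/3}\quad\text{for all }j.\tag{2}$$

**Step 1: The law of the ascent.** First fix the steps. Let $R_t$ be the function $x\mapsto H(u_t+x)$ on $\mathcal V_t$, minus its second-order Taylor polynomial. Its covariance is $k\rho(\langle x,x'\rangle/s_t)$.

For $t'\le t$, consider the value, gradient and Hessian of $H$ at $u_{t'}$ along $\mathcal V_{t'}$. Their covariances with $H(u_t+x)$ are polynomials of degree at most two in $x\in\mathcal V_t$. Hence $R_t$ is independent of them. The actual steps are functions of these observations, so $R_t$ has the same conditional law along the actual path.

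At the chosen increment, the value, gradient and Hessian of $R_t$ along $\mathcal V_{t+1}$ are independent. Their variances are read from $k\rho(\eta+\langle\cdot,\cdot\rangle/s_t)$, using
$$\rho'(\eta)=\frac{\eta^2}{1-\eta},\qquad\rho''(\eta)=\frac1{(1-\eta)^2}-1.$$
By optimality, the Taylor polynomial contributes no gradient along $\mathcal V_{t+1}$.

Write the gradient and Hessian at $u_t$ along $\mathcal V_t$ as $k\eta s_t^{-1/2}g_t$ and $ks_t^{-1}A_t$. Then $g_0=0$, $A_0$ is GOE, and
$$g_{t+1}\sim\mathcal N(0,I/k),\qquad A_{t+1}=(1-\eta)A_t|_{\mathcal V_{t+1}}+\sqrt{1-(1-\eta)^2}\ \mathrm{GOE},\tag{3}$$
$$H(u_{t+1})-H(u_t)=k\eta\,\Theta_t+\mathcal N(0,k\rho(\eta)).\tag{4}$$
All the new Gaussian terms are independent of each other and of the past, and
$$\Theta_t:=\max_{v\in\mathcal V_t,\,|v|=1}\Big(\sqrt\eta\,\langle g_t,v\rangle+\tfrac12\langle v,A_tv\rangle\Big).$$

**Step 2: A resolvent estimate.** We claim that w.h.p., for all $t\le T$ and $x_*\in\{\eta/4,\eta/2,\eta\}$,
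$$k^{-1}\operatorname{tr}(2\cosh x_*-A_t)^{-1}=e^{-x_*}+o(\eta).\tag{5}$$

Let $d\bar A=-\bar A\,d\theta+\sqrt2\,dB$ be the stationary $k\times k$ GOE Ornstein–Uhlenbeck process, and put $b=-\log(1-\eta)$. Let $A(0)=\bar A(0)$. For $tb<\theta\le(t+1)b$, let $A(\theta)$ be the compression of $\bar A(\theta)$ to $\mathcal V_{t+1}$. This realizes (3) with $A_t=A(tb)$. By a union bound on a fine grid and continuity, w.h.p. (2) holds for $\bar A(\theta)$ at all $\theta\le Tb=\Lambda$.

For $x\ge\eta/4$, write $\bar x=\min\{1,x\}$ and $\kappa=2\cosh x-2\asymp e^x\bar x^2$. Put $m_j=k^{-1}\operatorname{tr}(y-A)^{-j}$. If $y\ge2+\kappa/2$, then (2) and interlacing give $y-\lambda_i(A)\ge c(\kappa+(i/k)^{2/3})$. Hence
$$\|(y-A)^{-1}\|\le C/\kappa,\qquad m_j\le C\kappa^{3/2-j}\quad(j=2,3,4).\tag{6}$$

Fix $t$ and $x_*$, and let $x=x(\theta)=x_*+tb-\theta$. Define $y(\theta)$ by
$$y(0)=2\cosh x(0),\qquad y'=2m_1-y,$$
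and stop if $y$ falls to $2+\kappa/2$. Between compressions, Itô's formula gives
$$d(e^xm_1)=e^x\Big(\frac{2m_3}k\,d\theta+d\mathcal M\Big),\qquad d\langle\mathcal M\rangle=\frac{4m_4}{k^2}\,d\theta,$$
where $\mathcal M$ is a continuous martingale.

A compression to $v^\perp$ lowers the trace of the resolvent $\mathcal R$ by $\langle v,\mathcal R^2v\rangle/\langle v,\mathcal Rv\rangle\le\|\mathcal R\|$. By (6), the contributions to $e^xm_1-1$ up to time $\theta$ are bounded as follows.

- The initial error is $O(k^{\epsilon_0}/(k\bar x^2))$ by (2), since the semicircle value of $m_1$ at $2\cosh x$ is $e^{-x}$.
- The drift contributes $O(1/(k\bar x^2))$.
- The martingale term has quadratic variation $O(1/(k^2\bar x^4))$. By the exponential martingale inequality on dyadic ranges of $\bar x$, it is w.h.p. $O(\log k/(k\bar x^2))$ at all times.
- A compression at $x'$ contributes $O(1/(k\bar x'^2))$. The values $x'$ are at least $\eta$ apart, so the total is $O(\log k/(k\eta\bar x))$.

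Therefore $|m_1-e^{-x}|\le Ck^{\epsilon_0}/(k\eta\bar x)$.

The difference $\delta=y-2\cosh x$ satisfies $\delta'=2(m_1-e^{-x})-\delta$ and $\delta(0)=0$. Since $k\eta^3=k^{3\epsilon_0}$,
$$|\delta|\le\frac{Ck^{\epsilon_0}\log k}{k\eta}=o(\eta^2).$$
So the process is never stopped. At $\theta=tb$ we have $m_1=e^{-x_*}+o(\eta)$. Moving $y$ to $2\cosh x_*$ changes $m_1$ by $o(\eta^2)\cdot O(1/\eta)$, by (6). This proves (5).

**Step 3: The gain of a step.** For $t\ge1$ and $y>\lambda_{\max}(A_t)$, consider the convex function
$$\psi(y)=\frac y2+\frac\eta2\langle g_t,(y-A_t)^{-1}g_t\rangle.$$
At the three points in (5), the quadratic form is w.h.p. within $\sqrt{m_2/k}\,\log^2k=o(\eta)$ of its conditional mean $m_1$. Hence
$$\psi(2\cosh x_*)=1+\frac\eta2+\frac{x_*^2-\eta x_*}2+o(\eta^2).$$

The middle point has the smallest value. So $\psi$ has a minimizer $y_*$ between the outer two. The equation $\psi'(y_*)=0$ says that $v=\sqrt\eta\,(y_*-A_t)^{-1}g_t$ is a unit vector, and its objective value is $\psi(y_*)$. The quadratic form decreases in $y$, so
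$$\Theta_t\ge\psi(y_*)\ge1+\eta/2-\eta^2.$$
Also $\Theta_0\ge1-\eta^2$ by (2).

Now sum (4), using $\Lambda=T(\eta+\eta^2/2+O(\eta^3))$ and $T\eta=O(\log k)$. The terms $k\eta\Theta_t$ add up to at least $k\Lambda-O(k\eta^2\log k)$. The Gaussian terms have total variance $O(k\eta^2\log k)$. The lemma follows. ∎

### B. Proof of Lemma 9

For $\tau>0$ and $\omega\sim\mathcal N(0,I_k)$, let
$$E(u)=\exp\big(i\sqrt\tau\langle\omega,u\rangle+\tau|u|^2/2\big).$$
Then $\mathbb E_\omega[E(u)\overline{E(v)}]=e^{\tau q}$, where $q=\langle u,v\rangle$. In particular, homogeneous parts of $E$ of different degrees are uncorrelated.

Let $E_{\le2}$ be the second-order Taylor polynomial of $E$ at $0$. Draw $\tau$ uniformly from $[0,s^{-2}]$, and put $\phi=s^{-1}\tau^{-1/2}e^{-\tau/2}(E-E_{\le2})$. Then
$$\mathbb E[\phi(u)\overline{\phi(v)}]=\int_0^{s^{-2}}e^{-\tau}\sum_{j\ge3}\frac{(\tau q)^j}{j!}\,\frac{d\tau}\tau.$$
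For $|q|\le1-s/2$, this differs from $\rho(q)$ by $k^{-\omega(1)}$, and so do its derivatives. The same holds after conditioning on $|\omega|\le k$. Under this conditioning, $\phi$ and its first four derivatives are bounded by $k^{O(1)}$ on the unit ball.

Take $N$ independent copies $\phi_l$, and use the functions $\sqrt{k/N}\operatorname{Re}\phi_l$ and $\sqrt{k/N}\operatorname{Im}\phi_l$. If $N$ is a large power of $k$, Hoeffding's inequality on a net of size $e^{O(k\log k)}$ gives the covariance claim.

For the ascent, we use the following elementary fact. If $\Sigma$ is a $d\times d$ covariance matrix with $\|\Sigma-I\|\le\beta\le1/2$, then
$$\Big|\log\frac{d\mathcal N(0,\Sigma)}{d\mathcal N(0,I)}(x)\Big|\le C\beta(d+|x|^2).\tag{7}$$

Normalize the entries of $A_0$ and the new Gaussian terms in (3) and (4), and collect them in one vector of dimension at most $k^3$. This vector determines the path and $H(u_T)$. For a fixed path, its entries are linear functionals of the observed derivatives, with polynomially bounded coefficients. They are standard Gaussian for the ideal field. For the finite field, their covariance is $I+O(k^{-C+O(1)})$.

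By the chain rule, the density of the adaptively generated vector at a given value equals the Gaussian density for the path which that value determines. For large $C$, (7) shows that the two densities have ratio $1+O(k^{-D})$ on the ball of radius $k^2$. The ideal vector lies in this ball w.h.p., so Lemma 8 transfers. ∎

### C. Proof of Theorem 7

We first construct the weights. Put $K=\lceil k\log^4k\rceil$, and let $N$ denote an independent standard Gaussian vector.

**Lemma 14.** *Let $k^{-11}\le\kappa\le1$. There are $t_1,\dots,t_K>0$ with sum $1$ such that the following holds. Let $U=\sum_jU_j$ with independent $U_j\sim\mathcal N(0,t_jI)$. Let $\mathcal B$ be a box with*
$$\gamma(\mathcal B):=\mathbb P\big(\sqrt{1+\kappa^2}\,N\in\mathcal B\big)\ge2e^{-k\log^2k}.$$
*Then there are computable weights $L_j(U_1,\dots,U_j)>0$ with conditional mean $1$ and conditional second moment at most $e^2$. Their product is a function of $U$, and is at least*
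$$\frac{\mathbb P(U+\kappa N\in\mathcal B\mid U)}{2\gamma(\mathcal B)}.$$

*Proof.* Let $r_0,\dots,r_K$ be the geometric sequence from $1+\kappa^2$ to $\kappa^2$, and put $t_j=r_{j-1}-r_j$. Then $\beta:=t_j/r_{j-1}\le1/(k\log^2k)$. Define
$$f=1+\frac{\mathbf 1_{\mathcal B}}{\gamma(\mathcal B)},\qquad f_j(x)=\mathbb Ef(x+\sqrt{r_j}N),\qquad L_j=\frac{f_j(S_j)}{f_{j-1}(S_{j-1})},$$
where $S_j=U_1+\dots+U_j$. The claims about the mean and the product follow, since $f_0(0)=2$.

The function $F(x)=f(S_{j-1}+\sqrt{r_{j-1}}\,x)/f_{j-1}(S_{j-1})$ has Gaussian mean $1$ and is at most $e^{k\log^2k}$. Moreover $L_j=(\mathsf TF)(U_j/\sqrt{t_j})$, where $\mathsf T$ is the Gaussian noise operator with correlation $\sqrt\beta$. Nelson's hypercontractive inequality [29] gives
$$\|\mathsf TF\|_2\le\|F\|_{1+\beta}\le e.\qquad∎$$

Let $G$ be the finite field of Lemma 9, with its functions fixed. Put
$$\varrho=s^{-1/2},\qquad\sigma=k^{-7},\qquad\delta_0=k^{-12},\qquad\delta_1=k^{-15}.$$
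We work on the sphere of radius $\varrho$ with the fields
$$h_1(v)=G(r\hat v),\qquad h_2(v)=\sqrt k\sum_{i=1}^k\big(\alpha_i\cos(\varrho\hat v_i)+\beta_i\sin(\varrho\hat v_i)\big),$$
where the $\alpha_i,\beta_i$ are standard Gaussian.

The coefficient vector of each field is a sum of $K$ vectors selected by the payload. Their variances are those of Lemma 14, with $\kappa=\sigma$ for $h_1$ and $\kappa=k^{-11}$ for $h_2$. The lists have size $Q\in[K,2K]$, so the payload has $2K\log Q\le k\log^6k$ nats.

**Step 1: Local statistics.** Fix $b$ with $|b|=\varrho$, and let $u=r\hat b$ and $c=s\langle u,\nabla G(u)\rangle/k$. Define
$$J=(J_1,J_2,J_3)=\Big(\frac{h_1(b)-kc}{\sqrt{k(\Lambda-5/2)}},\ \sqrt k\,c,\ \frac{\nabla h_1(b)}{\sqrt k}\Big),\qquad V=\frac{\nabla h_2(b)}{\sqrt k}.$$
Both gradients lie in the tangent space $b^\perp$, on which $V$ is exactly standard Gaussian. The Hessian of $h_1$ restricted to $b^\perp$ is
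$$\mathsf H=k(A-cI),\qquad A:=r^2s\,\nabla^2G(u)|_{b^\perp}/k.$$

At $q=1-s$ we have
$$\rho=\Lambda-\tfrac32+O(s),\qquad s\rho'=1+O(s),\qquad s^2\rho''=1+O(s).$$
Differentiating the covariance now shows that $J$ is standard Gaussian and $A$ is an independent GOE matrix, up to an error $k^{-90}$ in the normalized covariance matrix. Let $\tilde J=\operatorname{Cov}(J)^{-1/2}J$, which is exactly standard Gaussian.

The ideal covariance of $h_1$ is
$$k\Big[\Lambda-\log\big(1+r^2\varrho^2|\hat v-\hat v'|^2/2\big)-q-q^2/2\Big],\qquad q=r^2\langle\hat v,\hat v'\rangle.$$
So its directional derivatives of orders one to three have variance $O(k)$ near the sphere. A union bound on a net of size $e^{O(k\log k)}$ gives the following, w.h.p.:

- Within distance $1$ of the sphere, $h_1$, $h_2$ and their first three derivatives have norm at most $k^2$.
- On the sphere, $|J|^2+|V|^2=O(k\log k)$. In particular, $|\tilde J-J|\le k^{-80}$.

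We assume these bounds, and also $|\zeta|\le2k$. The encoder aborts if it exceeds a polynomial time limit.

**Step 2: Reaching an approximate critical point.** Let $F=h_1+\sigma h_2$. Start from $\varrho\hat u_T$. Repeatedly add $\nabla F/(2k^2)$ and project to the sphere, until $|\nabla F|\le k^{-17}$. Call the result $v_*$.

Each step increases $F$ by at least $|\nabla F|^2/(4k^2)$, so $\sum|\nabla F|^2\le16k^4$. Hence there are at most $16k^{38}$ steps, of total length at most $8k^{19}$. Since $\varrho\ge k^{50}$, the value of $G_\zeta(r\hat v)$ changes by $o(1)$.

Let $v_0$ be the point of $\delta_0\mathbb Z^k$ nearest to $v_*$. Put $b=\varrho\hat v_0$ and $w=\hat b\otimes\hat b$. Then $|v_*-b|\le\sqrt k\,\delta_0$, and Lemma 8 gives
$$h_1(b)+z_0z\ge k\Lambda-\Delta-1.\tag{8}$$
From now on, all local statistics are taken at $b$.

**Step 3: The name.** The name has three parts.

The first part is $v_0$. We code it with the probability of its cell under $\mathcal N(0,\varrho^2I/k)$, which costs $\frac k2\log(2\pi e\varrho^2/k)-k\log\delta_0+O(1)$.

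The second part consists of $J_1$ and $J_2$, rounded to multiples $J_1',J_2'$ of $\sigma$. It costs $O(\log k)$.

For the third part, let $\mathcal L$ be the cubic lattice of spacing $\delta_1$ whose axes are $\hat b$ and the eigenvectors of $\mathsf H$. Let $x\in\mathcal L$ be nearest to $v_*-v_0$. Round the vectors $(1+1/k)\delta_0e_i$ to $\mathcal L$, and let $\mathsf B$ be the matrix with these columns. The third part is the class of $x$ modulo $\mathsf B\mathbb Z^k$, numbered using the Hermite normal form.

By Hadamard's inequality, there are at most $e^2(\delta_0/\delta_1)^k$ classes, and we use a fixed-length index of that size. Since $\delta_1=k^{-3}\delta_0$, we have $\|\mathsf B^{-1}x\|_\infty<1/2$. Hence the class determines $x$ once $h_1$ is known.

The names form a prefix-free code whose lengths do not depend on the fields. The actual name has length
$$\ell\le\frac k2\log\frac{2\pi e\varrho^2}k-k\log\delta_1+O(\log k).\tag{9}$$

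**Step 4: The weights.** For $h_1$, apply Lemma 14 with $U=\tilde J$ and the cube of side $\delta_1$ centered at $(J_1',J_2',0)$. Both Gaussian densities involved are constant on this cube up to a factor $1+o(1)$. So the product $R_1$ of the weights satisfies
$$\log R_1\ge(k+1)\log\frac1\sigma+\frac{J_1^2+J_2^2}2-\frac{|J_3|^2}{2\sigma^2}-O(1).\tag{10}$$

After these indices are decoded, the decoder knows $h_1$, the eigenvalues $\lambda_i$ of $\mathsf H$, and the tangential part $x^\perp$ of $x$. Taylor expansion of $\nabla F(v_*)$ at $b$ gives
$$\nabla h_1(b)+\mathsf Hx^\perp+\sigma\sqrt k\,V=\mathsf H\big(x^\perp-(v_*-b)^\perp\big)+O(k^{-16.5}).\tag{11}$$
The error term accounts for $k^{-17}$, $k^3\delta_0^2$ and $\sigma k^{5/2}\delta_0$.

Let $\mathcal B$ be the set of values of $V$ for which the $i$-th eigencoordinate of the left side of (11) has absolute value at most $(|\lambda_i|+1/k)\delta_1/2$, for every $i$. By (11), the actual $V$ lies in this box, at distance at least $k^{-10}$ from its boundary. Every point of $\mathcal B$ is within $O(k^{-3})$ of $-J_3/\sigma$.

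Apply Lemma 14 to $h_2$ with $U=V$ and this box. With $\mathcal D:=\prod_i(|\lambda_i|+1/k)$, the product $R_2$ satisfies
$$\log R_2\ge(k-1)\log\frac{\sigma\sqrt{2\pi k}}{\delta_1}+\frac{|J_3|^2}{2\sigma^2}-\log\mathcal D-O(1).\tag{12}$$

Both boxes have measure $e^{-O(k\log k)}$, as Lemma 14 requires. For other names, use weights $1$ whenever a box is undefined or too small.

Define $\Omega$ by
$$\log\mathcal D=k\log k+k\Big(\frac{c^2}4-\frac12\Big)+\Omega.$$
With $R=R_1R_2$, equations (9), (10) and (12) give
$$\ell-\log R\le\frac{k\Lambda}2-\frac{J_1^2}2-\frac{kc^2}4+\Omega+O(\log k).$$
Completing squares gives
$$\frac{J_1^2}2\ge h_1(b)-kc-\frac k2\Big(\Lambda-\frac52\Big),\qquad\frac{kc^2}4\ge kc-k.$$
Together with (8) and $z_0^2/2=k/4$, this yields
$$\begin{aligned}\ell-\log R&\le k\Lambda-h_1(b)-\frac k4+\Omega+O(\log k)\\&\le\frac{z^2}2-\frac{(z-z_0)^2}2+\Omega+\Delta+O(\log k).\end{aligned}\tag{13}$$

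**Step 5: A union bound over names.** It remains to bound $\Omega$ and the factor $\Xi=\prod_j(1+L_j/Q)$ of Lemma 5.

Let $X_d$ be a $d\times d$ symmetric Gaussian matrix with off-diagonal variance $1$ and diagonal variance $2$. Kösters' formula [28, Lemma 2.3], evaluated at conjugate arguments, states that for $0<t<1$,
$$\sum_{d\ge0}\mathbb E\big|\det(X_d-\alpha-i\beta)\big|^2\frac{t^d}{d!}=\frac{\exp\big(\frac{\alpha^2t}{1+t}+\frac{\beta^2t}{1-t}\big)}{(1-t)^{5/2}(1+t)^{1/2}}.$$
The formula is stated there for real arguments. It extends to complex ones because its coefficients are polynomials.

Since $(|\lambda|+1/k)^2\le(1+1/k)(\lambda^2+1/k)$, we have
$$\mathcal D^2\le e\,k^{k-1}\big|\det(\sqrt kA-\sqrt k\,c-i/k)\big|^2.$$
Keep the term $d=k-1$ of the series, and take $t=1-1/k$. This shows that $\mathbb Ee^{2\Omega}\le k^{O(1)}$ when $A$ is GOE, uniformly in $c$.

Now fix an arbitrary name, which determines $b$ and $w$. Then $z\sim\mathcal N(0,1)$ is independent of both fields, so $\Psi:=e^{z^2/2}/(1+z^2)$ has mean $O(1)$. By Lemma 14,
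$$\mathbb E[R\,\Xi\,\Psi]\le C(1+e^2/Q)^{2K}=O(1).$$

Let $\mathcal E$ be the event that $(\tilde J,\sqrt kA)$ has Euclidean norm at most $k^3$. By Step 1, it holds for the actual name. On $\mathcal E$, (7) lets us replace $A$ by a GOE matrix independent of $\tilde J$, at the cost of a factor $2$. Also $R_1$ and $c$ are functions of $\tilde J$, and $R_2$ has conditional mean $1$ given $h_1$. Hence
$$\mathbb E[R\,e^{2\Omega}\,\Psi\,\mathbf 1_{\mathcal E}]\le k^{O(1)}.$$

Multiply these two bounds by $e^{-\ell}$ and sum over all names. By Kraft's and Markov's inequalities, the actual name w.h.p. satisfies
$$\log R+\frac{z^2}2+\max\{2\Omega,\log\Xi\}\le\ell+O(\log k).$$
Combining this with (13) gives
$$\max\{2\Omega,\log\Xi\}+\frac{(z-z_0)^2}2\le\Omega+2\Delta.$$

Hence $\Omega\le2\Delta$, and then $\log\Xi+(z-z_0)^2/2\le4\Delta$. In particular, $z^2/2=(1+o(1))k/4$. By Lemma 5 and (13), the net length is w.h.p. at most
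$$\ell-\log R+\log\Xi+O(\log k)\le\frac{z^2}2+O(\Delta)\le\frac{z^2}2+k^{1/3+\epsilon}.\qquad∎$$

### D. Proof of Lemma 13

Discard outputs with $p_Y(y)=0$. Define
$$(\Pi\lambda)(x)=\sum_y\lambda_y\,p_{X|Y}(x|y).$$
This map preserves coordinate sums. It is onto because the rows of $W$ are linearly independent, so it has a linear right inverse $\Pi^+$. Products and quotients of vectors below are entrywise. Put $\gamma=\log^{-6}n$.

**The process.** We maintain a probability vector $\lambda$ on the outputs such that $\pi=\Pi\lambda$ is the posterior of $X$. We also maintain an auxiliary positive vector $\omega$. Initially $\lambda=\omega=p_Y$.

In each round, let the *leader* $y_*$ maximize $\omega_y$, and put
$$a_y=\gamma(\mathbf 1\{y=y_*\}-\lambda_{y_*}),\qquad\mu=\frac{\Pi(\lambda a)}\pi.$$
Then $|\mu(x)|\le\gamma$ and $\sum_x\pi(x)\mu(x)=0$. After observing $V$, let $\pi'$ be the new posterior, and set
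$$\delta=\pi'-\pi(1+\mu V),\qquad\omega'=\omega(1+aV),\qquad\lambda'=\lambda(1+aV)+\Pi^+\delta.$$
Thus $\Pi\lambda'=\pi'$. Both $V$ and $\delta$ have conditional mean zero, so $\lambda$ is a martingale.

Declare *failure* if $|V|>\log n$, or if some $\lambda_y'/\omega_y'$ leaves $[1/2,2]$. After a failure, freeze the state and use $\mu=0$. The output $\tilde Y$ is the final leader.

**The non-leaders stay comparable.** Up to a common factor, a round changes only the leader's $\omega_y$, and it does so by a factor in $[1/2,2]$. By induction, the ratio of the second largest to the smallest coordinate of $\omega$ never exceeds the larger of $2$ and its initial value. Hence, before failure,
$$\lambda_{y_*}\ge c,\qquad\lambda_y\ge c(1-\lambda_{y_*})\quad\text{for all }y.\tag{14}$$

**Failure is unlikely.** Expanding $\pi'\propto\pi e^{\mu V-\mu^2/2}$ gives
$$\|\delta\|_1\le C(1+V^2)e^{3\gamma|V|}\sum_x\pi(x)\mu(x)^2.$$
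By Jensen's inequality, the last sum is at most $\sum_y\lambda_ya_y^2\le\gamma^2(1-\lambda_{y_*})$. By (14), the relative error $\theta_y=(\Pi^+\delta)_y/\lambda_y$ therefore satisfies
$$|\theta_y|\le C\gamma^2(1+V^2)e^{3\gamma|V|}.$$
It has conditional mean zero. Restricting to $|V|\le\log n$ changes the conditional means of $\theta_y$, $V$ and $V^2$ by $n^{-\omega(1)}$.

On this event, the increment of $\log(\lambda_y/\omega_y)$ is $\theta_y+O(\gamma^3\log^3n)$, and it has size $O(\gamma^2\log^2n)$. Over $T'$ rounds, the total drift is $O(1/\log n)$, and the squared increment bounds sum to $O(\log^{-6}n)$. By Azuma's inequality, failure has probability $n^{-\omega(1)}$.

**Convergence.** Let $\Phi=\sum_{y\ne y'}\sqrt{\lambda_y\lambda_{y'}}$. For $|\alpha|,|\beta|\le1/2$,
$$\sqrt{(1+\alpha)(1+\beta)}\le1+\frac{\alpha+\beta}2-\frac{(\alpha-\beta)^2}{12}.$$
Apply this to the relative increments of $\lambda_y$ and $\lambda_{y'}$. For a pair containing the leader, they differ by $\pm\gamma V+O(\gamma^2\log^2n)$. By (14), these pairs make up a constant fraction of $\Phi$. Hence
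$$\mathbb E[\Phi';\text{ no failure}\mid\text{past}]\le(1-c\gamma^2)\Phi.$$

Since $T'\gamma^2\ge\log^2n$, the final $\Phi$ is $n^{-\omega(1)}$ with probability $1-n^{-\omega(1)}$. By (14), $\Phi\ge c\sqrt{1-\lambda_{y_*}}$. So the final $\lambda$ is within $n^{-\omega(1)}$ of the point mass at $\tilde Y$, which proves (ii).

The stopped martingale $\lambda$ has mean $p_Y$. It is bounded by $C(1+|V|)$ at the failure step, so failure contributes $n^{-\omega(1)}$ to this mean. Hence $\mathbb P(\tilde Y=y)=p_Y(y)+n^{-\omega(1)}$. Finally, (i) follows from (ii) and
$$\mathbb P(X=x,\tilde Y=y)=\mathbb E\big[\pi_{T'}(x)\mathbf 1\{\tilde Y=y\}\big].\qquad∎$$
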